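\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,eucal,mathrsfs,enumitem,mathtools,microtype}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{plain}
\newcounter{theoremintro}
\newtheorem{theoremi}[theoremintro]{Theorem}

\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\fA}{{\sf A}}
\newcommand{\fF}{{\sf F}}
\newcommand{\fS}{{\sf S}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Pb}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ad}{Ad}
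\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\allowdisplaybreaks

\begin{document}

\title{Jiang--Su stability for dynamical alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let a countable amenable group act minimally on the Cantor set, and suppose that every nonempty
open set has nonamenable rigid stabilizer in the topological full group. We prove that
$C^*_\lambda (G)$ is $\cZ$-stable for every group $G$ lying between the alternating group and the
topological full group. For these groups this lifts the McDuff theorem of Kerr and Petrakos from
the trace norm to the operator norm, answering a question of theirs, and it produces
uncountably many simple finitely generated groups with $\cZ$-stable reduced C$^*$-algebra.
The same construction shows that $C^*_\lambda (G)$ is selfless and has strict comparison and
real rank zero. It also gives $\cZ$-stability for a class of generalized wreath products
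with nonamenable acting group.
\end{abstract}

\maketitle

\section{Introduction}

Tensorial absorption is detected by central sequences. A separable II$_1$ factor absorbs the
hyperfinite II$_1$ factor, i.e., is {\it McDuff}, exactly when its central sequence algebra is
noncommutative \cite{McD70}. A separable unital C$^*$-algebra absorbs the Jiang--Su algebra $\cZ$,
i.e., is {\it $\cZ$-stable}, exactly when its central sequence algebra contains a unital copy of
$\cZ$ \cite{TomWin07}. Commutators are measured with the trace norm in the first case and with the
operator norm in the second, and so for an ICC group $G$ the $\cZ$-stability of $C^*_\lambda (G)$
implies that the factor $\sL G$ is McDuff. The standard tool for passing in the other direction,
from tracial central sequences to $\cZ$-stability, is the theory of Matui and Sato \cite{MatSat12}.
It depends on nuclearity, which the reduced C$^*$-algebra of a nonamenable group never has.

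Topological full groups provide a natural test case. An action $\Gamma\curvearrowright X$ of a
countable group on the Cantor set has a topological full group $[[\Gamma\curvearrowright X]]$, and
inside it sits Nekrashevych's alternating group $\fA (\Gamma ,X)$, which is simple and finitely
generated for minimal subshifts over finitely generated groups \cite{Nek19}. Suppose that $\Gamma$
is infinite and amenable, that the action is topologically free, and that $G$ lies between these
two groups. Then $G$ need not be amenable \cite{EleMon13}, but Kerr and Tucker-Drob proved that
$\sL G$ has property Gamma \cite{KerTuc23}, and Kerr and Petrakos proved that it is McDuff
\cite{KerPet23}. More recently Kerr and Petrakos established stable rank one for
$C^*_\lambda (G)$ when $\Gamma$ is torsion-free and the action is a minimal subshift on at least
four symbols with what they call a specification ridge \cite{KerPet26}. They left open whether any
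of the algebras $C^*_\lambda (G)$ is $\cZ$-stable, is selfless, or has strict comparison.

We answer all three questions. Call the action {\it locally nonamenable} if for every nonempty open
set $U\subseteq X$ the rigid stabilizer of $U$, i.e., the group of elements of
$[[\Gamma\curvearrowright X]]$ which are the identity off $U$, is nonamenable. This is the
criterion of Le Boudec and Matte Bon for C$^*$-simplicity \cite{LeBMat18}.

\begin{theoremi}\label{T-Z}
Let $\Gamma\curvearrowright X$ be a minimal locally nonamenable action of a countable amenable
group on the Cantor set, and let $G$ be a group with
$\fA (\Gamma ,X)\subseteq G\subseteq [[\Gamma\curvearrowright X]]$.
Then $C^*_\lambda (G)$ is $\cZ$-stable.
\end{theoremi}

The actions in Theorem~8.7 of \cite{KerTuc23} are locally nonamenable, and so are all of the
actions covered by the theorem of \cite{KerPet26}, as is shown in those papers. We thus obtain
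uncountably many pairwise nonisomorphic simple finitely generated groups whose reduced
C$^*$-algebra is $\cZ$-stable. To our knowledge no such group was known before.

Theorem~\ref{T-Z} makes no freeness assumption. Theorem~\ref{T-Z stronger} shows in addition that
the amenability of $\Gamma$ can be weakened to the amenability of its action on one generic orbit,
and that for amenable $\Gamma$ minimality can be dropped when there are enough free subgroups.

Some nonamenability is necessary, since for amenable $G$ the algebra $C^*_\lambda (G)$ has a
character and so is not $\cZ$-stable. The best conceivable statement for minimal actions of
amenable groups is therefore that $C^*_\lambda (G)$ is $\cZ$-stable if and only if $G$ is
nonamenable. We obtain this dichotomy for the product of an arbitrary such action with the dyadic
odometer (Example~\ref{E-odometer}), but we have not been able to prove it in general. It would
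follow from Theorem~\ref{T-Z} if every minimal action with nonamenable topological full group were
locally nonamenable, and we know neither a proof of this nor a counterexample. Scarparo has shown
that the nonamenability of $\fA (\Gamma ,X)$ does suffice for C$^*$-simplicity \cite{Sca23}.

Since we do not know whether these groups are exact, $\cZ$-stability alone gives comparison only
with respect to quasitraces. The form of our central sequences lets us go further and verify
Robert's selflessness \cite{Rob25}.

\begin{theoremi}\label{T-selfless}
Let $G$ be as in Theorem~\ref{T-Z}. Then $C^*_\lambda (G)$ is selfless. Its canonical trace is its
only normalized $2$-quasitrace, and it has strict comparison, stable rank one, and real rank zero.
\end{theoremi}

The closest precedent is the recent theorem of Bruce and Geffen that the reduced C$^*$-algebra of
Thompson's group $F$ is $\cZ$-stable and selfless \cite{BruGef26}. They obtain local copies of
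$\cZ$ from the self-similarity of $F$ and a theorem on infinite tensor powers \cite{OAI26b}. Near an
endpoint of the interval these copies are permuted through the amenable group $\Zb$, so that
equivariant $\cZ$-stability for amenable groups applies. Neither step is available to us. Our
rigid stabilizers change with the scale, and the group that permutes them is nonamenable.

As in \cite{KerTuc23,KerPet23}, we begin with commuting copies of a subgroup, supported near the
points of a large finite piece of an orbit $Y$ and permuted by a given finite subset of $G$.
An almost invariant unit vector $\xi\in\ell^2 (Y)$ then gives sums $\sum_y \xi (y)x_y$ which are
almost central in trace norm. Because the terms $x_y$ commute, the operator norm of such a sum is
governed by $\| \xi \|_1$, whereas for freely independent terms it would be governed by
$\| \xi \|_2$. We therefore index the terms by finite subsets $E\subseteq Y$ and construct
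elements $x_E$ which behave like free semicirculars as long as the index sets overlap.
This calls for an almost invariant probability measure on the finite subsets of $Y$ such that
{\it any two sets in its support intersect}. Our main observation is that such measures exist.
One takes a random level of a F{\o}lner tower, which is a set of positive density in $Y$, and adds
to it a number of independent random points from a much larger F{\o}lner set. With high
probability the added points meet every level of the tower.

The elements $x_E$ are built from approximate semicircular systems in the C$^*$-algebra of a rigid
stabilizer. These are easy to find when there are free subgroups, as there are in the examples of
\cite{KerTuc23,KerPet26}. To get them from nonamenability alone we need matrix coefficients,
and hence unital finite-dimensional subalgebras without characters. The obstacle here, as pointed
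out in \cite{KerPet26}, is the trivial representation of a finite subgroup, and we move it by a
counting argument (Lemma~\ref{L-divisible}).

Several ingredients are borrowed. The principle that overlapping tensor legs create freeness
underlies the matrix models of Charlesworth and Collins \cite{ChaCol21}. The splitting of group
unitaries into creation and annihilation parts goes back to Haagerup and Pisier \cite{HaaPis93},
and our deduction of selflessness from such a splitting follows Ozawa \cite{Oza25}. Sparse
decompositions of nonamenable Cayley graphs are familiar from work on Dixmier's unitarizability
problem (see \cite{GerGruMonTho20}), and combining them with random frames, as we do in
Lemma~\ref{L-frames}, is in the spirit of the recent solution of that problem \cite{OAI26a}.
No result of \cite{OAI26a,OAI26b} is used in our proofs.

The method also gives a C$^*$-algebraic counterpart, for a narrower class of actions, of the theorem
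on generalized wreath products in \cite{KerPet23}. Given an action $\Gamma\curvearrowright Y$ on a
set, call a permutation $g$ of $Y$ a {\it piecewise translation} if there is a finite set
$K\subseteq\Gamma$ with $gy\in Ky$ for all $y\in Y$. Groups of piecewise translations can be
nonamenable already for $\Zb\curvearrowright\Zb$.

\begin{theoremi}\label{T-wreath}
Let a countable amenable group act on a countable set $Y$ without finite orbits, and let $G$ be a
countable group of piecewise translations of $Y$. Then $C^*_\lambda (H\wr_Y G)$ is $\cZ$-stable
for every countable group $H$ containing the free group $F_2$.
\end{theoremi}

Section~\ref{S-proof} contains the definitions and the proof of Theorem~\ref{T-Z}.
Theorems~\ref{T-selfless} and \ref{T-wreath} are proved in Sections~\ref{S-selfless} and
\ref{S-wreath}.

\section{Proof of Theorem~\ref{T-Z}}\label{S-proof}

We write $[n]=\{ 1,\dots ,n\}$, $e$ for the identity of a group, $u_g$ for the unitaries of its
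left regular representation, and $\tau$ for the canonical trace. The reduced C$^*$-algebra of a
subgroup is regarded as a subalgebra of that of the ambient group. Fix a free ultrafilter $\omega$
on $\Nb$ and write $A_\omega$ for the norm ultrapower of a C$^*$-algebra $A$. An action on a set is
{\it amenable} if it has an invariant mean, i.e., an invariant finitely additive probability measure.

Let $\Gamma\curvearrowright X$ be a continuous action of a countable group on the Cantor set.
A {\it piecewise translation} between clopen subsets of $X$ is a homeomorphism which agrees near
each point with an element of $\Gamma$. Those from $X$ to itself form the {\it topological full
group} $\fF =[[\Gamma\curvearrowright X]]$. A {\it tower} of height $n$ over a nonempty clopen set
$V$ consists of piecewise translations from $V$ onto $n$ pairwise disjoint sets, called the
{\it levels}. We use these maps to identify the union of the levels with $V\times [n]$, so that
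permutations of $[n]$ define elements of $\fF$. The elements obtained from towers of height two
are {\it transpositions}. The $3$-cycles obtained from towers of height three generate the
{\it alternating group} $\fA =\fA (\Gamma ,X)$, which is normal in $\fF$. (One gets the same group,
by subdividing bases, if the maps defining a tower are required to be single elements of $\Gamma$.)
For a clopen set $U$ we write $\fF_U$ for its rigid stabilizer in $\fF$, set
$\fA_U =\fA\cap\fF_U$, and write $\fS_U$ for the group generated by the transpositions in $\fF_U$.
If the action is minimal then all orbits are infinite and every nonempty clopen set contains
towers of every height.

A point of $X$ is {\it regular} if every element of $\Gamma$ which fixes it is the identity on some
neighbourhood of it. The same is then true of every element of $\fF$ which fixes it.
The boundary of the fixed point set of a homeomorphism is nowhere dense, and so regular points
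exist by Baire's theorem. Since every action of an amenable group on a set is amenable,
Theorem~\ref{T-Z} is contained in case (a) of the following result.

\begin{theorem}\label{T-Z stronger}
Let $\Gamma\curvearrowright X$ be an action of a countable group on the Cantor set and let $x_0$
be a regular point with infinite orbit. Suppose that one of the following holds:
\begin{enumerate}[label=\rm(\alph*)]
\item the action is minimal and locally nonamenable, and $\Gamma\curvearrowright\Gamma x_0$ is amenable,
\item $\Gamma$ is amenable, and $\fA_U$ contains $F_2$ for every clopen neighbourhood $U$ of $x_0$.
\end{enumerate}
Then there are isometries $L_1 ,L_2 ,\dots\in\cB (\ell^2 (\fF ))_\omega$ with pairwise orthogonal
ranges which commute with $C^*_\lambda (\fF )$ and satisfy
$L_i +L_i^* \in C^*_\lambda (\fA )_\omega$. Moreover, $C^*_\lambda (G)$ is $\cZ$-stable for every
group $G$ with $\fA\subseteq G\subseteq\fF$.
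\end{theorem}

The last assertion follows from the first by the next lemma.

\begin{lemma}\label{L-criterion}
Let $A\subseteq\cB (\cH )$ be a separable unital C$^*$-algebra. Suppose that there are isometries
$L_1 ,L_2 ,\dots\in\cB (\cH )_\omega \cap A'$ with pairwise orthogonal ranges such that
$L_i +L_i^* \in A_\omega$ for all $i$. Then $A$ is $\cZ$-stable.
\end{lemma}

\begin{proof}
By the uniqueness of the Cuntz algebra $\mathcal{O}_\infty$ we may identify the $L_i$ with the
creation operators on the full Fock space. The elements $L_i +L_i^*$ then form a free semicircular
system, and the vacuum state is a faithful trace on the C$^*$-algebra they generate
\cite{VoiDykNic92}. Continuous functional calculus turns them into free Haar unitaries, and so
$A_\omega \cap A'$ contains $C^*_\lambda (F_\infty )$ unitally. The latter algebra contains $\cZ$
unitally \cite[Section~6.3]{Rob12}. Thus $A$ is $\cZ$-stable by the central sequence criterion
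\cite[Theorem~2.2]{TomWin07}.
\end{proof}

We begin the construction with its combinatorial part. A family of nonempty sets is
{\it intersecting} if no two of its members are disjoint.

\begin{lemma}\label{L-intersecting}
Let $\Gamma\curvearrowright Y$ be an action on a countable set without finite orbits and let $S$ be
a finite set of piecewise translations of $Y$. Suppose that either
\begin{enumerate}[label=\rm(\alph*)]
\item $Y$ is the orbit of a regular point $x_0$ for a minimal action $\Gamma\curvearrowright X$ on
the Cantor set, $\Gamma\curvearrowright Y$ is amenable, and $S\subseteq\fF$, or
\item $\Gamma$ is amenable.
\end{enumerate}
Let $Z\subseteq Y$ be finite and let $\eps >0$. Then there is a probability measure $\nu$ on a finite
intersecting family of finite subsets of $Y\setminus Z$ such that $\| s\nu -\nu \|_1 \leq\eps$ for
all $s\in S$.
\end{lemma}

\begin{proof}
We may assume that $\delta :=\eps /7$ is less than $1$. Fix a $\Gamma$-invariant mean $\mu$ on $Y$.
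It is invariant under all piecewise translations, and it vanishes on finite sets because the orbits
are infinite. We claim that there are a nonempty finite set $T\subseteq\Gamma$, a set
$B\subseteq Y$ with $\mu (B)>0$, and for each $s\in S$ a set $T_s \subseteq T$ with
$|T_s |\geq (1-\delta )|T|$ and an injection $\sigma_s :T_s \to T$ such that
\begin{gather}\label{E-pattern}
sty=\sigma_s (t)y \qquad\text{for all } s\in S,\ t\in T_s ,\ y\in B.
\end{gather}
Call a nonempty finite set $D\subseteq Y$ {\it F{\o}lner} if $|sD\setminus D|\leq\delta |D|$ for all
$s\in S$. If $y\in Y$ and $t\mapsto ty$ is a bijection from $T$ onto a F{\o}lner set, then there
are $T_s$ and $\sigma_s$ as required for which (\ref{E-pattern}) holds at this one point $y$.

In case (a), F{\o}lner sets exist because $\mu$ is $S$-invariant, and so we can arrange for
(\ref{E-pattern}) to hold at $x_0$. By regularity it then holds on an open neighbourhood $U$ of $x_0$.
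Put $B=U\cap Y$. By minimality finitely many translates of $B$ cover $Y$, so that $\mu (B)>0$.

In case (b), take a finite set $K\subseteq\Gamma$ with $sy\in Ky$ for all $s\in S$ and $y\in Y$,
and a nonempty finite set $F\subseteq\Gamma$ with $\sum_{k\in K} |kF\Delta F|\leq\delta |F|$. For
$y\in Y$, the image $\alpha$ of the uniform probability measure on $F$ under $t\mapsto ty$ satisfies
$\sum_{k\in K} \| k\alpha -\alpha \|_1 \leq\delta$. By the layer cake formula some nonempty level
set $D=\{ \alpha >c\} \subseteq Fy$ satisfies $\sum_{k\in K} |kD\Delta D|\leq\delta |D|$, and so is
F{\o}lner. Thus at every $y$ we can satisfy (\ref{E-pattern}) with $T\subseteq F$. There are only
finitely many possibilities for the data $(T,(T_s ,\sigma_s )_{s\in S} )$, and so one of them works
on a set $B$ of positive mean. This proves the claim.

Removing finitely many points from $B$, we may assume that $TB\cap Z=\emptyset$. Put
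$\beta =\mu (B)/4$ and choose $r\in\Nb$ with $|T|(1-\beta )^r \leq\delta$. The finitely supported
probability measures $\eta$ on $Y\setminus Z$ with $\eta (B)\geq 2\beta$ form a convex set whose
weak$^*$ closure contains $\mu$. By Day's convexity argument one of them satisfies
\[
\| g\eta -\eta \|_1 \leq\min \{ \beta ,\delta /r\} \qquad\text{for all } g\in S\cup T.
\]
Put $B_0 =B\cap\supp\eta$. Then $\eta (tB_0 )\geq\eta (B_0 )-\beta\geq\beta$ for all $t\in T$.

Choose $t\in T$ uniformly at random and $y_1 ,\dots ,y_r \in Y$ according to $\eta$, all
independently, and let $\nu_0$ be the law of the finite set
\[
E=tB_0 \cup \{ y_1 ,\dots ,y_r \} \subseteq Y\setminus Z .
\]
For $s\in S$ the laws of $stB_0$ and $tB_0$ are within $2\delta$ in $\ell^1$-norm by
(\ref{E-pattern}), and hence
$\| s\nu_0 -\nu_0 \|_1 \leq 2\delta +r\| s\eta -\eta \|_1 \leq 3\delta$. The event that
$\{ y_1 ,\dots ,y_r \}$ meets $t' B_0$ for every $t' \in T$ has probability at least
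$1-|T|(1-\beta )^r \geq 1-\delta$. Let $\nu$ be the law of $E$ conditioned on this event. Then
$\| \nu -\nu_0 \|_1 \leq 2\delta$, and so $\| s\nu -\nu \|_1 \leq 7\delta =\eps$. Every set in the
support of $\nu$ contains one of the sets $t' B_0$ and meets all of them, and so the support is
intersecting.
\end{proof}

For a countable group $H$ let $C^*_u (H)\subseteq\cB (\ell^2 (H))$ be the uniform Roe algebra,
which is generated by $C^*_\lambda (H)$ and the multiplication operators $\ell^\infty (H)$.
Suppose that $H$ is a subgroup of $\Lambda$ and that $\theta :\Lambda\to H$ is equivariant for left
multiplication by $H$. Such maps always exist. Identifying $\ell^2 (\Lambda )$ with
$\ell^2 (H)\otimes\ell^2 (\theta^{-1} (e))$, we get a unital embedding
\begin{gather}\label{E-Roe}
\pi_\theta :C^*_u (H)\to C^*_u (\Lambda ),\qquad \pi_\theta (u_h )=u_h ,\qquad
\pi_\theta (f)=f\circ\theta \quad (f\in\ell^\infty (H)).
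\end{gather}

\begin{definition}
A countable group $H$ {\it admits Fock families} if for all $N\in\Nb$ and $\delta >0$ there are
isometries $\ell_1 ,\dots ,\ell_N \in C^*_u (H)$ with pairwise orthogonal ranges such that
$\dist (\ell_c +\ell_c^* ,C^*_\lambda (H))<\delta$ for all $c\in [N]$.
\end{definition}

By (\ref{E-Roe}) this property passes from a subgroup to the ambient group. To verify it, it is enough
to find, for all $N$ and $\eta >0$, elements $a_1 ,\dots ,a_N \in C^*_u (H)$ with
\begin{gather}\label{E-Fock}
a_c +a_c^* \in C^*_\lambda (H) \quad\text{and}\quad \| a_c^* a_d -\delta_{cd} \| \leq\eta
\qquad\text{for all } c,d\in [N].
\end{gather}
Indeed if $N\eta <1$ then the row $a=(a_1 ,\dots ,a_N )$ is within $N\eta$ of the isometric row
$a(a^* a)^{-1/2}$.

For example, $F_\infty$ admits Fock families, and hence so does every countable group containing
$F_2$. To see this, following \cite{HaaPis93}, take disjoint sets $I_1 ,\dots ,I_N$ each consisting
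of $n$ free generators and their inverses, and let $P_g$ be the indicator function of the set of
reduced words beginning with the letter $g$. Then $P_g u_g =u_g (1-P_{g^{-1}} )$, and so the elements
$a_c =(2n)^{-1/2} \sum_{g\in I_c} P_g u_g$ satisfy
\[
a_c +a_c^* =\frac{1}{\sqrt{2n}} \sum_{g\in I_c} u_g ,\qquad
a_c^* a_d =\delta_{cd} \Big( 1-\frac{1}{2n} \sum_{g\in I_c} P_g \Big) .
\]

The next lemma combines Fock families with intersecting families to produce estimates in operator norm.

\begin{lemma}\label{L-central}
Let $S$ be a finite set of permutations of a set $Y$, let $0<\eps <1$, and let $\nu$ be a probability
measure on a finite intersecting family $\sE$ of finite subsets of $Y$ with
$\| s\nu -\nu \|_1 \leq\eps^2$ for all $s\in S$. Put $Y_0 =\bigcup\sE$ and $Y_1 =Y_0 \cup SY_0$.
Let $H$ admit Fock families, let $A\subseteq\cB (\cH )$ be a unital C$^*$-algebra, and let $u_s$ for
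$s\in S$ be unitaries on $\cH$. Suppose that $\pi_y :C^*_u (H)\to\cB (\cH )$ for $y\in Y_1$ are unital
$*$-homomorphisms with pairwise commuting ranges such that
\[
\pi_y (C^*_\lambda (H))\subseteq A \quad\text{and}\quad \Ad u_s \circ\pi_y =\pi_{sy}
\qquad\text{for all } y\in Y_0 ,\ s\in S.
\]
Then for every $n$ the C$^*$-algebra generated by the ranges of the $\pi_y$ for $y\in Y_0$ contains
elements $L_1 ,\dots ,L_n$ such that, for all $i,j\in [n]$ and $s\in S$,
\[
\| L_i^* L_j -\delta_{ij} \| \leq\eps ,\qquad \dist (L_i +L_i^* ,A)\leq\eps ,\qquad
\| u_s L_i u_s^* -L_i \| \leq 2\eps .
\]
\end{lemma}

\begin{proof}
Choose $N$ so that $|\sE |2^{|Y_0 |} N^{-1/2} \leq\eps /2$. Take isometries
$\ell_{i,c} \in C^*_u (H)$ for $(i,c)\in [n]\times [N]$ with pairwise orthogonal ranges and with
$\ell_{i,c} +\ell_{i,c}^*$ within $\delta$ of $C^*_\lambda (H)$, where $\delta$ is specified below.
For $E\subseteq Y_1$ put
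\[
\ell_{i,c}^E =\prod_{y\in E} \pi_y (\ell_{i,c} ),\qquad
L_{i,E} =\frac{1}{\sqrt{N}} \sum_{c=1}^N \ell_{i,c}^E .
\]
For a fixed nonempty $E$ the operators $\ell_{i,c}^E$ are isometries with pairwise orthogonal ranges,
and so $L_{i,E}$ is an isometry. Writing the sum below as a row times a column, we also get
\begin{gather}\label{E-row}
\Big\| \sum_{c=1}^N \ell_{i,c}^E (\ell_{i,c}^F )^* \Big\| \leq
\begin{cases}
1 & \text{if $E$ and $F$ are nonempty,}\\
\sqrt{N} & \text{if exactly one of them is empty.}
\end{cases}
\end{gather}
If $E\cap F\neq\emptyset$ then $(\ell_{i,c}^E )^* \ell_{j,d}^F =0$ unless $(i,c)=(j,d)$, as one sees by
looking at a common point. Thus in this case
\[
L_{i,E}^* L_{j,F} =\frac{\delta_{ij}}{N} \sum_{c=1}^N \ell_{i,c}^{F\setminus E} (\ell_{i,c}^{E\setminus F} )^* ,
\]
and (\ref{E-row}) yields
\begin{gather}\label{E-orthogonal}
\| L_{i,E}^* L_{j,F} \| \leq N^{-1/2} \qquad\text{whenever $E\cap F\neq\emptyset$ and $(i,E)\neq (j,F)$.}
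\end{gather}

For a function $\zeta$ on the subsets of $Y_1$ write $L_i (\zeta )=\sum_E \zeta (E)L_{i,E}$. If
$\zeta$ is supported on an intersecting family with at most $|\sE |$ members, then
(\ref{E-orthogonal}) and the Cauchy--Schwarz inequality give
\begin{gather}\label{E-Khintchine}
\big\| L_i (\zeta )^* L_j (\zeta )-\delta_{ij} \| \zeta \|_2^2 \big\|
\leq N^{-1/2} \| \zeta \|_1^2 \leq\eps \| \zeta \|_2^2 .
\end{gather}
Put $\xi =\nu^{1/2}$ and $L_i =L_i (\xi )$. The first of the required inequalities is then a case of
(\ref{E-Khintchine}).

For $s\in S$ we have $u_s L_i u_s^* -L_i =L_i (s\xi -\xi )$. Write $s\xi -\xi =\zeta_1 +\zeta_2$
with $\zeta_1$ supported on $\sE$ and $\zeta_2$ on $s\sE\setminus\sE$. Both of these families are
intersecting, and so by (\ref{E-Khintchine})
\[
\| u_s L_i u_s^* -L_i \| \leq\sqrt{2} (\| \zeta_1 \|_2 +\| \zeta_2 \|_2 )
\leq 2\| s\xi -\xi \|_2 \leq 2\| s\nu -\nu \|_1^{1/2} \leq 2\eps .
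\]

Finally, for $E\in\sE$ consider
\[
x_{i,E} =\frac{1}{\sqrt{N}} \sum_{c=1}^N \prod_{y\in E} \pi_y (\ell_{i,c} +\ell_{i,c}^* )
=\frac{1}{\sqrt{N}} \sum_{F\subseteq E} \sum_{c=1}^N \ell_{i,c}^F (\ell_{i,c}^{E\setminus F} )^* .
\]
The terms with $F=E$ and $F=\emptyset$ add up to $L_{i,E} +L_{i,E}^*$, and every other $F$
contributes at most $N^{-1/2}$ in norm by (\ref{E-row}). By our choice of $N$ it follows that
$L_i +L_i^*$ is within $\eps /2$ of $\sum_{E\in\sE} \xi (E)x_{i,E}$. This last sum is a fixed
polynomial in the operators $\pi_y (\ell_{i,c} +\ell_{i,c}^* )$, which have norm at most $2$ and lie
within $\delta$ of $A$. It is therefore within $\eps /2$ of $A$ if $\delta$ is small enough in terms
of $N$, $\sE$, and $\eps$.
\end{proof}

These lemmas suffice for case (b) of Theorem~\ref{T-Z stronger}. For case (a) we have to produce
Fock families without using free subgroups. Say that a unital C$^*$-algebra {\it has large matrix
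blocks} if for every $k$ it contains a unital finite-dimensional C$^*$-subalgebra all of whose simple
summands have matrix size at least $k$.

\begin{lemma}\label{L-frames}
Let $H$ and $H'$ be countable groups such that $H$ is nonamenable and $C^*_\lambda (H' )$ has large
matrix blocks. Then $H\times H'$ admits Fock families.
\end{lemma}

\begin{proof}
Fix $N\in\Nb$ and $0<\eta <1$. We will show that for every sufficiently large $k$ there are
$a_1 ,\dots ,a_N \in C^*_u (H)\otimes M_k$ with $a_c +a_c^* \in C^*_\lambda (H)\otimes M_k$ and
$\| a_c^* a_d -\delta_{cd} \| \leq 4\eta$. Taking a direct sum over the summands of a suitable
finite-dimensional subalgebra of $C^*_\lambda (H' )$ then gives (\ref{E-Fock}) for $H\times H'$, with
$4\eta$ in place of $\eta$.

Put $\beta =\eta /5$ and $\kappa =\beta^2 /2$, and choose $\rho >0$ so that
$N\rho\leq\beta^2 \kappa$ and $\rho (1-\log\rho )<\beta^2 \kappa /2$. For $I\subseteq [n]$ let
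$P_I \in M_n$ be the coordinate projection. We claim that if $n$ is large and
$\kappa n\leq k\leq 2\kappa n$ then there are $n\times k$ matrices $W_1 ,\dots ,W_N$ such that
\begin{gather}\label{E-RIP}
\| W_c^* W_c -1\| \leq\eta \quad\text{and}\quad
\Big\| P_I \Big( \frac{n}{k} W_c W_d^* -\delta_{cd} \Big) P_I \Big\| \leq\eta
\end{gather}
for all $c,d\in [N]$ and all $I\subseteq [n]$ with $|I|\leq\rho n$. This is the restricted isometry
property of Gaussian matrices \cite{CanTao05}, and we recall the argument. If $Z$ is a $p\times q$
matrix of independent standard real Gaussians with $q\leq p$, then with probability at least
$1-2\exp (-t^2 /2)$ its singular values are within $\sqrt{q} +t$ of $\sqrt{p}$
\cite[Theorem~II.13]{DavSza01}. In particular, if $q\leq\beta^2 p$ then
$\| p^{-1} Z^* Z-1\| \leq\eta$ with probability at least $1-2\exp (-\beta^2 p/2)$. Let
$W_c =n^{-1/2} Z_c$ for independent $n\times k$ Gaussian matrices $Z_c$. Apply the estimate to each
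$Z_c$, and also, for each $I$, to the $k\times N|I|$ matrix whose columns are the rows of
$Z_1 ,\dots ,Z_N$ indexed by $I$. Since there are at most $\exp (\rho (1-\log\rho )n)$ sets $I$, the
probability that (\ref{E-RIP}) fails is at most
\[
2N\exp (-\beta^2 n/2)+2\exp \big( \rho (1-\log\rho )n-\beta^2 \kappa n/2\big) ,
\]
which is less than $1$ for large $n$. This proves the claim.

By Kesten's theorem there are $g_1 ,\dots ,g_m \in H$, not necessarily distinct, with
$\| \sum_j u_{g_j} \| \leq\rho m$. Repeating the list, we can replace $m$ by any of its multiples.
Thus for every sufficiently large $k$ we may assume that $\rho m\geq 1$, that $n:=2m$ satisfies
$\kappa n\leq k\leq 2\kappa n$, and that we have matrices as in (\ref{E-RIP}).

Consider the multigraph on $H$ with one edge from $x$ to $g_j x$ for each $(x,j)\in H\times [m]$. The
number of edges with both endpoints in a finite set $F$ is
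$\langle \sum_j u_{g_j} 1_F ,1_F \rangle \leq\rho m|F|$. By Hall's marriage theorem we can therefore
assign each edge to one of its endpoints so that no vertex receives more than
$\lceil \rho m\rceil \leq\rho n$ edges. Regard $H\times [n]$ as the set of half-edges, the two halves
of the edge $(x,j)$ being $(x,j)$ and $(g_j x,m+j)$. The self-adjoint unitary
\[
\sigma =\sum_{j=1}^m \big( u_{g_j} \otimes e_{m+j,j} +u_{g_j}^* \otimes e_{j,m+j} \big)
\in C^*_\lambda (H)\otimes M_n
\]
exchanges the two halves of each edge. Select from each edge the half at its assigned endpoint
(either half, in the case of a loop), and let $P\in\ell^\infty (H)\otimes M_n$ be the indicator
function of the selected halves. Then $\sigma P\sigma =1-P$, and the value of $P$ at each point of
$H$ has the form $P_I$ with $|I|\leq\rho n$.

Writing $W_c$ for $1\otimes W_c$, put $a_c =(n/k)^{1/2} W_c^* P\sigma W_c$. Since
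$P\sigma +\sigma P=\sigma$, we have
\[
a_c +a_c^* =(n/k)^{1/2} W_c^* \sigma W_c \in C^*_\lambda (H)\otimes M_k .
\]
By (\ref{E-RIP}), the product $a_c^* a_d =W_c^* \sigma P(\frac{n}{k} W_c W_d^* )P\sigma W_d$ is within
$\eta (1+\eta )\leq 2\eta$ of $\delta_{cd} W_c^* (1-P)W_c$. Moreover $W_c^* W_c$ is within $\eta$
of $1$, and
\[
\| W_c^* PW_c \| =\| PW_c W_c^* P\| \leq (1+\eta )k/n\leq\eta .
\]
Hence $\| a_c^* a_d -\delta_{cd} \| \leq 4\eta$.
\end{proof}

\begin{lemma}\label{L-divisible}
Let $\Gamma\curvearrowright X$ be minimal and locally nonamenable and let $U\subseteq X$ be a nonempty
clopen set. Then $C^*_\lambda (\fS_U )$ has large matrix blocks.
\end{lemma}

\begin{proof}
If $U_1 ,\dots ,U_r$ are disjoint nonempty clopen subsets of $U$ then $C^*_\lambda (\fS_U )$ contains
the tensor product of the algebras $C^*_\lambda (\fS_{U_i} )$. It is thus enough to find, for every
$U$, a unital $*$-homomorphism $M_2 \oplus M_3 \to C^*_\lambda (\fS_U )$. We will construct a finite
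subgroup $K$, depending on a parameter $N$, whose averaging projection is subequivalent to $O(N)$
copies of a projection $p$, while $\Cb K$ has room for on the order of $N^2$ copies of $p$. In this
proof we write $g$ for $u_g$.

Take a tower $W\times [512]\subseteq U$. Since $\fF_W$ is nonamenable, there are
$h_1 ,\dots ,h_d \in\fF_W$ with $\| \sum_i h_i \| \leq d/2$. Put
$\Omega =\{ e,h_1 ,\dots ,h_d \}$ and fix an integer $N\geq |\Omega |$.

The set $W$ contains a tower $V_0 \times [N]$, and by minimality the rest of $W$ is a finite disjoint
union of translates of clopen subsets of $V_0$. Partitioning $V_0$ according to these subsets, we get
a partition of $W$ into finitely many towers of height at least $N$. Cutting up the tall ones, we may
assume that all heights lie between $N$ and $2N$. Let $V$ be the union of the first levels. Then $W$
contains a tower $V\times [N]$, so that $U$ contains a tower $V\times [M]$ with $M=512N$. Moreover
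there is a piecewise translation from $W$ onto a clopen subset of $Q:=V\times [2N]$. Through it we
let $\fF_W$ act faithfully on $Q$, fixing the points outside of that subset. Write $\pi :Q\to V$ for
the projection. The first $8N$ levels of $V\times [M]$ form four copies of $Q$, and we write
$q^{(1)} ,\dots ,q^{(4)}$ for the copies of a point $q\in Q$.

For $h\in\Omega$ let $r_h \in\fS_U$ be the involution which exchanges $q^{(1)}$ with $(hq)^{(2)}$ and
$q^{(3)}$ with $(hq)^{(4)}$ for all $q\in Q$. The element $r_e r_h$ preserves the first copy of $Q$
and acts there as $h$. Passing to a quotient group cannot decrease the reduced norm of a sum of
group elements, and so $\| \sum_i r_e r_{h_i} \| \leq d/2$. For each unit vector
$\psi\in\ell^2 (\fS_U )$ there is therefore an $i$ with $\| r_e r_{h_i} \psi -\psi \| \geq 1$, and
hence
\begin{gather}\label{E-gap}
\max_{h\in\Omega} \big\| \tfrac12 (1-r_h )\psi \big\|^2 \geq\frac{1}{16} .
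\end{gather}

Fix $h\in\Omega$, and call distinct points $q,q' \in Q$ adjacent if $\pi q=\pi q'$ or
$\pi hq=\pi hq'$. Each point has fewer than $4N$ neighbours, and these are its images under finitely
many fixed-point-free homeomorphisms of $Q$. Partition $Q$ into finitely many clopen sets containing
no adjacent points, and colour these sets in turn, giving each point the least colour not yet used
by its neighbours. This partitions $Q$ into clopen sets $C_{h,1} ,\dots ,C_{h,4N}$, possibly empty,
on each of which both $\pi$ and $\pi h$ are injective. Restricting $q$ to $C_{h,j}$ in the definition
of $r_h$, we write $r_h$ as a product of commuting elements $r_{h,j}$ with $r_{h,j}^2 =e$. Then
\begin{gather}\label{E-union}
\tfrac12 (1-r_h )\leq\sum_{j=1}^{4N} \tfrac12 (1-r_{h,j} ).
\end{gather}

For a clopen partition $\sP$ of $V$, let $K=\Alt (M)^{\sP} \subseteq\fS_U$ be the finite group which
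applies an even permutation to the levels of $V\times [M]$ separately over each member of $\sP$. For
given $h$ and $j$, the sets $C_{h,j}^{(1)}$, $(hC_{h,j} )^{(2)}$, $C_{h,j}^{(3)}$, $(hC_{h,j} )^{(4)}$
are disjoint and each of them meets every fibre $\{ v\} \times [M]$ at most once. We can thus take
$\sP$ so fine that, for all $h$ and $j$, some element of $K$ moves these four sets into the levels
$1,2,3,4$, respectively.

Fix $h$ and $j$ for the moment and put $m=M/2$. For $a\in [m]$ let $t_a \in\fS_U$ exchange
$(\pi q,2a-1)$ with $(\pi hq,2a)$ for all $q\in C_{h,j}$. The $t_a$ commute, and $r_{h,j}$ is
conjugate under $K$ to $t_1 t_2$. Every permutation of $t_1 ,\dots ,t_m$ is implemented by an
element of $K$, because exchanging two pairs of levels is an even permutation. Put
\[
x_{h,j} =(t_1 -t_2 )(t_3 -t_4 ).
\]
Let $\psi\in\ell^2 (\fS_U )$ be a $K$-invariant unit vector. The joint spectral distribution of
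$t_1 ,\dots ,t_m$ with respect to $\psi$ is a permutation-invariant probability measure $\Pb$ on
$\{ \pm 1\}^m$. Condition on the number of minus signs. If one of the two signs occurs at most once,
then $t_1 \neq t_2$ has conditional probability at most $2/m$. If both occur at least twice, then the
event that $t_1 \neq t_2$ and $t_3 \neq t_4$ has conditional probability at least $m^{-4}$. Therefore
\begin{align*}
\big\| \tfrac12 (1-r_{h,j} )\psi \big\|^2 =\Pb (t_1 \neq t_2 )
&\leq\frac{2}{m} +m^4 \, \Pb (t_1 \neq t_2 ,\, t_3 \neq t_4 )\\
&\leq\frac{2}{m} +m^4 \| x_{h,j} \psi \|^2 .
\end{align*}
As $4N\cdot 2/m=1/32$, this combines with (\ref{E-gap}) and (\ref{E-union}) to give
\begin{gather}\label{E-below}
\sum_{h\in\Omega} \sum_{j=1}^{4N} zx_{h,j}^* x_{h,j} z\geq\frac{1}{32m^4} z,
\qquad\text{where } z=\frac{1}{|K|} \sum_{g\in K} g.
\end{gather}

For $b\in [M/4]$ let $w_b \in K$ be the permutation $(4b-3\ \ 4b-1)(4b-2\ \ 4b)$ of the levels. These
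are commuting involutions. For $a<b$ let $p_{ab} \in\Cb K$ be their joint spectral projection on
which $w_a$ and $w_b$ equal $-1$ and all of the others equal $1$. The $\binom{128N}{2}$ projections
$p_{ab}$ are pairwise orthogonal, conjugate under $K$, and orthogonal to $z$. Put $p=p_{12}$.
Conjugation by $w_b$ exchanges $t_{2b-1}$ with $t_{2b}$ and fixes the other $t_a$, so that
$px_{h,j} z=x_{h,j} z$ for all $h$ and $j$. By (\ref{E-below}) the column $(x_{h,j} z)_{h,j}$ has a
polar decomposition over $C^*_\lambda (\fS_U )$, and so $z$ is Murray--von Neumann subequivalent to
the direct sum of $4N|\Omega |\leq 4N^2$ copies of $p$.

Write $\Cb K=\Cb z\oplus\bigoplus_l M_{k_l}$. The nontrivial irreducible representations of
$\Alt (M)$ have dimension at least $M-1$, and so $k_l \geq 5$ for all $l$. Take a unital
$*$-homomorphism $\varphi :M_2 \oplus M_3 \to\bigoplus_l M_{k_l}$ in which $M_3$ has multiplicity at
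most one in each summand, and put $f=\varphi (e_{11} ,0)$ and $f' =\varphi (e_{22} ,0)$. In $M_{k_l}$
the rank of $f$ is at least $(k_l -3)/2\geq k_l /5$, while the rank of $p$ is at most
$k_l /\binom{128N}{2} \leq k_l /(20N^2 )$. It follows that $z$ is equivalent in
$C^*_\lambda (\fS_U )$ to a projection $f_0 \leq f$. Let $f_0' \leq f'$ be the image of $f_0$ under
conjugation by $\varphi (e_{21} ,0)$. In the orthogonal decomposition
\[
1=\big( (f-f_0 )+(f' -f_0' )\big) +\big( z+f_0 +f_0' \big) +\varphi (0,1)
\]
the first term is a sum of two equivalent projections, and each of the other two terms is a sum of
three equivalent projections. This gives the desired $*$-homomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-Z stronger}]
We first check that $\fA_U$ admits Fock families for every clopen neighbourhood $U$ of $x_0$. In case
(b) this holds because it contains $F_2$. In case (a), note that $\fS_V$ is nonamenable for every
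nonempty clopen set $V$. Indeed, take a tower $W\times [2]\subseteq V$ and for $h\in\fF_W$ let $t_h$
be the transposition which exchanges $(w,1)$ with $(hw,2)$ for all $w\in W$. Restriction to the
first level maps the group generated by the elements $t_e t_h$ onto $\fF_W$.
Now take a tower $V\times [2]\subseteq U$. Splitting $V$ into two nonempty clopen sets and applying
Lemmas~\ref{L-frames} and \ref{L-divisible}, we see that $\fS_V$ admits Fock families. Letting
$\fS_V$ act simultaneously on both levels turns each transposition into an even permutation of the
levels of a tower of height four, and so embeds $\fS_V$ into $\fA_U$. Thus $\fA_U$ admits Fock
families.

Let $S\subseteq\fF$ be finite, $0<\eps <1$, and $n\in\Nb$. Apply Lemma~\ref{L-intersecting} to
$Y=\Gamma x_0$ with tolerance $\eps^2$ to get a measure $\nu$, and let $Y_0$ and $Y_1$ be as in
Lemma~\ref{L-central}. For each $y\in Y_1$ choose $g_y \in\fF$ with $g_y x_0 =y$. For $s\in S$ and
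$y\in Y_0$ the element $g_{sy}^{-1} sg_y$ fixes $x_0$. By regularity there is a clopen neighbourhood
$U$ of $x_0$ on which all of these elements are the identity, and we may assume that the sets $g_y U$
for $y\in Y_1$ are pairwise disjoint.

Put $H=\fA_U$ and $C=\fF_{X\setminus U}$, so that $HC\cong H\times C$. Choose a set $R$ of
representatives for the right cosets of $HC$ in $\fF$ and define $\theta :\fF\to H$ by
$\theta (hcr)=h$ for $h\in H$, $c\in C$, and $r\in R$. This map is $H$-equivariant and invariant under
left multiplication by $C$, and so the range of the embedding $\pi_\theta$ in (\ref{E-Roe}) commutes
with $u_c$ for all $c\in C$. Define
\[
\pi_y =\Ad u_{g_y} \circ\pi_\theta :C^*_u (H)\to\cB (\ell^2 (\fF )) \qquad (y\in Y_1 ).
\]
Since $g_{sy}^{-1} sg_y \in C$, we have $\Ad u_s \circ\pi_y =\pi_{sy}$ for $s\in S$ and $y\in Y_0$.
Since $\fA$ is normal, $\pi_y (C^*_\lambda (H))\subseteq C^*_\lambda (\fA )$. For $y\neq y'$ we have
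$g_{y'} Hg_{y'}^{-1} \subseteq g_y Cg_y^{-1}$, and so the range of $\pi_y$ commutes with
$\pi_{y'} (C^*_\lambda (H))$. The same holds with $y$ and $y'$ exchanged, and the two images of
$\ell^\infty (H)$ consist of multiplication operators. Hence the ranges of $\pi_y$ and $\pi_{y'}$
commute.

We can therefore apply Lemma~\ref{L-central} with $A=C^*_\lambda (\fA )$. Doing so along a sequence
in which $S$ increases to $\fF$, $\eps\to 0$, and $n\to\infty$, we obtain the required isometries in
the ultrapower. Lemma~\ref{L-criterion} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{T-selfless}}\label{S-selfless}

A separable unital C$^*$-algebra $A\neq\Cb$ with a faithful trace $\tau$ is {\it selfless} if for some
unital C$^*$-algebra $C\neq\Cb$ with a GNS-faithful state $\kappa$ the diagonal embedding
$A\to A_\omega$ extends to a state-preserving embedding of the reduced free product
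$(A,\tau )*(C,\kappa )$. In that case $A$ is simple, has stable rank one and strict comparison with
respect to $\tau$, and has $\tau$ as its only normalized $2$-quasitrace
\cite[Theorems~2.6 and 3.1]{Rob25}.

\begin{proof}[Proof of Theorem~\ref{T-selfless}]
Put $A=C^*_\lambda (G)$. We saw in the proof of Theorem~\ref{T-Z stronger} that for every nonempty
clopen set $U$ the group $\fA_U$ contains a copy of a nonamenable group $\fS_V$. Thus the rigid
stabilizers in $G$ of nonempty open sets are nonamenable, and so $G$ is C$^*$-simple
\cite{LeBMat18}. It therefore has Powers' averaging property \cite{Haa16,Ken20}: given a finite set
$\Omega\subseteq G\setminus \{ e\}$ and $\eps >0$, there are $g_1 ,\dots ,g_n \in G$ with
\[
\Big\| \frac1n \sum_{j=1}^n u_{g_j}^* u_s u_{g_j} \Big\| <\eps \qquad\text{for all } s\in\Omega .
\]
Replacing this list by the list of all products $g_j g_k^{-1}$, we may assume that the same
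inequality holds for $g_1^{-1} ,\dots ,g_n^{-1}$.

Let $L_1 ,L_2 ,\dots$ be given by Theorem~\ref{T-Z stronger} and put
$R_j^\pm =(L_{2j-1} \pm iL_{2j} )/\sqrt{2}$. These are again isometries with pairwise orthogonal
ranges which commute with $A$, and $c_j :=R_j^+ +(R_j^- )^*$ belongs to $A_\omega$. The isometry
\[
T=\frac{1}{\sqrt{2n}} \sum_{j=1}^n \big( u_{g_j} R_j^+ +u_{g_j}^* R_j^- \big)
\]
satisfies $T+T^* =(2n)^{-1/2} \sum_j (u_{g_j} c_j +c_j^* u_{g_j}^* )\in A_\omega$ and
\[
\| T^* u_s T\| =\Big\| \frac{1}{2n} \sum_{j=1}^n
\big( u_{g_j}^* u_s u_{g_j} +u_{g_j} u_s u_{g_j}^* \big) \Big\| <\eps
\qquad\text{for all } s\in\Omega .
\]
A diagonal argument over $\Omega$ and $\eps$ now yields an isometry
$T\in\cB (\ell^2 (\fF ))_\omega$ with $T+T^* \in A_\omega$ and $T^* aT=\tau (a)1$ for all $a\in A$.

From here we follow \cite[Section~5]{Oza25}. As explained there, the universal C$^*$-algebra generated
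by $A$ and an isometry $T$ with $T^* aT=\tau (a)1$ is the reduced free product of $(A,\tau )$ and the
Toeplitz algebra with its vacuum state. By \cite{BlaDyk01}, the subalgebra generated by $A$ and
$T+T^*$ is $D=(A,\tau )*(C([-2,2]),\kappa )$, where $\kappa$ is the semicircle law. We thus get a
unital $*$-homomorphism $D\to A_\omega$ extending the diagonal embedding. The second free factor
contains a unitary of trace zero, and the first contains unitaries $u,v$ with
$\tau (u)=\tau (v)=\tau (u^* v)=0$. Hence $D$ is simple with a unique tracial state \cite{Avi82}, and
our $*$-homomorphism is injective and trace-preserving. Thus $A$ is selfless, which gives all of the
assertions except for real rank zero.

Since $G$ contains finite cyclic groups of arbitrarily large order, the traces of projections in
matrix algebras over $A$ are dense in $[0,\infty )$. Let $a$ be a positive element of the
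stabilization of $A$ which is not Cuntz equivalent to a projection. Then $0$ is an accumulation point
of its spectrum, and so there are $\eps_n \searrow 0$ for which the ranks
$d_\tau ((a-\eps_n )_+ )$ are finite and strictly increasing. By strict comparison there are
projections $p_n$ with $(a-\eps_n )_+ \precsim p_n \precsim (a-\eps_{n+1} )_+$. Every element of the
Cuntz semigroup is therefore the supremum of an increasing sequence of classes of projections. For
C$^*$-algebras of stable rank one this is equivalent to real rank zero \cite{CowEllIva08}.
\end{proof}

For the following actions our results give a complete dichotomy.

\begin{example}\label{E-odometer}
Let $\Gamma_0 \curvearrowright X_0$ be any minimal action of a countable amenable group on the Cantor
set, let $\Zb$ act by translation on the $2$-adic integers $\Zb_2$, and consider the product action
of $\Gamma =\Gamma_0 \times\Zb$ on $X=X_0 \times\Zb_2$, which is minimal. The map
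$(x,z)\mapsto (x,2^n z)$ conjugates $\fF$ into the rigid stabilizer of $X_0 \times 2^n \Zb_2$. Every
nonempty open set $U\subseteq X$ contains a nonempty clopen set of the form
$U_0 \times (a+2^j \Zb_2 )$. For large $n$ the space $X_0$ is covered by $2^{n-j}$ translates of
$U_0$, and then a piecewise translation carries $X_0 \times 2^n \Zb_2$ into $U$. Thus the rigid
stabilizer of $U$ contains a copy of $\fF$, and the action is locally nonamenable as soon as $\fF$
is nonamenable. For $\fA\subseteq G\subseteq\fF$ we conclude that the nonamenability of $G$, the
$\cZ$-stability of $C^*_\lambda (G)$, and the selflessness of $C^*_\lambda (G)$ are all equivalent.
\end{example}

\section{Generalized wreath products and $\cZ$-stability}\label{S-wreath}

The generalized wreath product $H\wr_Y G$ is the semidirect product $H^{\oplus Y} \rtimes G$ in which
$G$ permutes the coordinates. Here the commuting subgroups required by Lemma~\ref{L-central} are
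given in advance. The only new point is that the sets in the intersecting family must avoid a
prescribed finite set.

\begin{proof}[Proof of Theorem~\ref{T-wreath}]
Put $\Lambda =H\wr_Y G$. For $y\in Y$, identify $H$ with its copy $H_y \subseteq\Lambda$ at the
coordinate $y$, and define $\theta_y :\Lambda\to H$ by $\theta_y (ag)=a_y$ for $a\in H^{\oplus Y}$ and
$g\in G$. This map is $H_y$-equivariant, is invariant under left multiplication by $H_{y'}$ for
$y' \neq y$, and satisfies $\theta_{sy} (s\gamma )=\theta_y (\gamma )$ for $s\in G$ and
$\gamma\in\Lambda$. The associated embeddings $\pi_y :C^*_u (H)\to\cB (\ell^2 (\Lambda ))$ from
(\ref{E-Roe}) therefore have commuting ranges, map $C^*_\lambda (H)$ into $C^*_\lambda (\Lambda )$,
and satisfy $\Ad u_s \circ\pi_y =\pi_{sy}$ for all $s\in G$. The group $H$ admits Fock families
because it contains $F_2$.

Let $S\subseteq G$ and $Z\subseteq Y$ be finite, $0<\eps <1$, and $n\in\Nb$. Apply case (b) of
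Lemma~\ref{L-intersecting} with tolerance $\eps^2$ and then Lemma~\ref{L-central} with
$A=C^*_\lambda (\Lambda )$. Since $Y_0$ is disjoint from $Z$, the resulting operators
$L_1 ,\dots ,L_n$ commute with $u_h$ for all $h\in H^{\oplus Z}$. Letting $S$ and $Z$ increase to $G$
and $Y$ while $\eps\to 0$ and $n\to\infty$, we obtain isometries as in Lemma~\ref{L-criterion}, and
so $C^*_\lambda (\Lambda )$ is $\cZ$-stable.
\end{proof}

\end{document}
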